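\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\newcommand{\Zed}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}

\title[Linear representations detect stretch factors]{Linear representations of mapping class groups detect stretch factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a sequence of integral representations $\rho_m$ of the mapping class group of a surface of any genus, with dimension polynomial in $m$. For every mapping class $\varphi$, the $m$th root of the spectral radius of $\rho_m(\varphi)$ converges to the largest stretch factor of $\varphi$. By a theorem of McMullen, the homology of finite covers does not in general detect this number, even in the limit. Our representations come from symmetric powers of the homology of a branched cover whose branch points are allowed to move. They also give equivariant maps from Teichm\"uller space to symmetric spaces which, after rescaling, recover the Teichm\"uller metric in the limit. We close by saying what is still missing for linearity.
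\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a connected oriented surface of genus $g$ with $n$ punctures and no boundary, where $2g-2+n>0$ and $(g,n)\ne(0,3)$. Its {\em mapping class group} $\Mod(\Sigma)$ consists of the isotopy classes of orientation preserving homeomorphisms. Every mapping class $\varphi$ has a power $\varphi^N$ which is a product of Dehn twists and pseudo-Anosov maps with disjoint supports. The {\em entropy} $h(\varphi)$ is $\frac1N\log\lambda$, where $\lambda$ is the largest stretch factor of these pseudo-Anosov maps, or $\lambda=1$ if there are none. A finite dimensional rational representation is {\em integral} if it preserves a lattice. The spectral radius of a matrix $M$ is written $r(M)$.

Bigelow and Budney \cite{BB} deduced from the linearity of the braid groups \cite{Bigelow,Krammer} that the mapping class group of the closed genus two surface is linear. In higher genus the question is open, and we do not settle it; see \cite{Brevidelli} for lower bounds on the dimension of a faithful representation. We answer the accompanying question of whether finite dimensional representations can see the dynamics and geometry of the group. In every genus we construct integral representations $\rho_m$, of dimension polynomial in $m$, such that
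\[
\lim_{m\to\infty}\frac1m\log r(\rho_m(\varphi))=h(\varphi)
\qquad\text{for every }\varphi\in\Mod(\Sigma).
\]
We also attach equivariantly to each point $X$ of Teichm\"uller space a Euclidean norm $\|\cdot\|_X$ on the space of $\rho_m$, in such a way that
\[
\lim_{m\to\infty}\frac1m\log\max_{v\neq0}\frac{\|v\|_X}{\|v\|_Y}
\]
is the Teichm\"uller distance from $X$ to $Y$.

The stretch factor of a pseudo-Anosov map becomes visible in homology once its foliations are orientable. This can be arranged by branching over the singular points, but those points depend on the map. In Section~\ref{REPS} we therefore let the branch points range over the whole surface, and take homology with coefficients in a high symmetric power of the homology of the cover. Section~\ref{NORMS} bounds the resulting matrices from above. In Section~\ref{TRACES} we write their traces as sums over fixed configurations of branch points. The symmetric power amplifies the configurations that orient the foliations, and these all have the same sign. This proves the first formula. The second is deduced in Section~\ref{TEICH}, and Section~\ref{REMARKS} returns to linearity.

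Lower bounds for entropy from twisted homology go back to Fried \cite{Fried}, and Band and Boyland \cite{BandBoyland} determined when the Burau bound is sharp. Koberda \cite{Koberda} showed that the homology of finite covers determines the Nielsen--Thurston type. Hadari \cite{Hadari}, for surfaces with boundary, and Liu \cite{Liu}, in general, proved that a class of positive entropy has spectral radius greater than one on some finite cover. However, McMullen \cite{McMullen} proved that if a pseudo-Anosov map has a singularity of odd order away from the punctures, then the supremum of these spectral radii is strictly less than the stretch factor. Quantum representations recover the stretch factor on the four-holed sphere \cite{AMU}, and for certain maps of punctured spheres whose foliations are oriented by a double cover branched at the punctures \cite{EJ}. We know of no earlier sequence of representations that recovers it for all mapping classes in genus two or more.

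Several ingredients are borrowed. Taking homology over a moving point is the method of Lawrence \cite{Lawrence} and of Long and Moody \cite{Long}. Covers with a moving branch point are familiar from the constructions of Kodaira and Parshin. Fixed point theory on configuration spaces was applied to braids by Jiang and Zheng \cite{JZ}, and twisted Lefschetz numbers are central to \cite{Liu}.

Throughout, $K=2|\chi(\Sigma)|$. A {\em $k$-tuple} is an ordered tuple $z$ of $k$ distinct points of $\Sigma$, and $\Sigma_z$ is its complement. Homeomorphisms preserve orientation. The letter $C$ denotes a positive constant, which may change from line to line. It depends on $\Sigma$ and on choices made once and for all, but never on a mapping class or on the degree of a symmetric power.

\section{The representations}\label{REPS}

Here we define $\rho_m$ and verify its algebraic properties.

\begin{thm}\label{integral}
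Each $\rho_m$ is an integral representation of $\Mod(\Sigma)$, and there is a number $b$ such that $\dim\rho_m=O(m^b)$.
\end{thm}

A {\em $k$-point representation} $W$ assigns a finite dimensional rational vector space $W(z)$ to every $k$-tuple $z$. It also assigns, functorially, an isomorphism $W(z)\to W(z')$ to every isotopy class of homeomorphisms $(\Sigma,z)\to(\Sigma,z')$. This is equivalent to a representation of the mapping class group of $(\Sigma,z)$ for one $z$. In particular, a $0$-point representation is a representation of $\Mod(\Sigma)$.

Let $W$ be a $(k+1)$-point representation and $z$ a $k$-tuple. Pushing the last point along paths makes the spaces $W(z,y)$, for $y\in\Sigma_z$, into a local system on $\Sigma_z$. Put
\[
(\cH W)(z)=\bigoplus_{i=0}^2H_i\bigl(\Sigma_z;W(z,\cdot)\bigr).
\]
A homeomorphism $(\Sigma,z)\to(\Sigma,z')$ is covered by an isomorphism of local systems, so it acts on homology. If it is isotopic to the identity relative to $z$, then this isomorphism is parallel transport along the isotopy, and the action is trivial. Thus $\cH W$ is a $k$-point representation. We grade the iterates $\cH^lW$ by total homological degree.

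We shall apply $\cH$ to the homology of a finite cover, which is chosen as follows.

\begin{lem}\label{cover}
There is an integer $D$ with the following property. Let $z$ be a $k$-tuple with $k\le K$, and let $\widehat\Sigma_z$ be the cover of $\Sigma_z$ defined by the intersection of all subgroups of $\pi_1\Sigma_z$ of index at most $D$. If $Y\subset\Sigma_z$ is a connected essential subsurface, then every homomorphism $w\colon\pi_1Y\to\Zed/2$ vanishes on the fundamental group of each component of the preimage of $Y$.
\end{lem}

\begin{proof}
Suppose $w\neq0$ and choose $\gamma\in\pi_1Y$ with $w(\gamma)\ne0$. Finitely generated subgroups of surface groups are separable \cite{Scott}. So $\pi_1\Sigma_z$ has a subgroup of finite index which contains $\ker w$ but not $\gamma$, and this subgroup meets $\pi_1Y$ in exactly $\ker w$. There are only finitely many triples $(z,Y,w)$ up to homeomorphism and isotopy. Let $D$ bound the resulting indices.
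\end{proof}

The cover $\widehat\Sigma_z$ is finite and characteristic. Let $G$ be its deck group. Every homeomorphism lifts, uniquely up to $G$, so
\[
W_{k,j}(z)=\bigl(\Sym^jH_1(\widehat\Sigma_z;\Q)\bigr)^G
\]
is a $k$-point representation for each $j\ge0$. Define
\[
V_{k,j}=\cH^kW_{k,j},
\qquad
\rho_m=\bigoplus_{k=0}^{K}\ \bigoplus_{j=0}^{m}V_{k,j}.
\]

\begin{proof}[Proof of Theorem \ref{integral}]
Integral homology gives an invariant lattice in $W_{k,j}$. If $W$ has an invariant lattice, then homology with coefficients in that lattice gives one in $\cH W$. The surface $\Sigma_z$ has the homotopy type of a finite complex, so $\dim\cH W\le C\dim W$. We may therefore take $b$ to be the largest first Betti number of the covers $\widehat\Sigma_z$.
\end{proof}

\section{Norms}\label{NORMS}

For each $l\le K$ fix an $l$-tuple. Write $\Sigma_l$ for its complement and $\Gamma_l$ for the mapping class group fixing it, so that $\Gamma_0=\Mod(\Sigma)$. Fix a complete hyperbolic metric of finite area on $\Sigma_l$, and two simple closed geodesics $\alpha,\alpha'$ that fill. For $f\in\Gamma_l$ let
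\[
|f|=\ell(f(\alpha))+\ell(f(\alpha')),
\]
where $\ell$ is geodesic length. This number is bounded away from zero. Our goal in this section is the following upper bound.

\begin{thm}\label{upper}
The space of each $\rho_m$ has a Euclidean norm such that
\[
\|\rho_m(\varphi)\|\le(C|\varphi|)^{m+K}
\]
for all $\varphi\in\Mod(\Sigma)$. Consequently $\log r(\rho_m(\varphi))\le(m+K)\,h(\varphi)$.
\end{thm}

We use two graphs in $\Sigma_l$. The first is $A=\alpha\cup\alpha'$. Its complementary regions are disks and once-punctured disks, so it carries the fundamental group. The second is the $1$-skeleton $B$ of a geodesic triangulation, which we take to be ideal if $\Sigma_l$ has punctures. Its dual graph $B^*$ also carries the fundamental group. We need two standard facts.

\begin{enumerate}
\item[(a)] Every $f\in\Gamma_l$ has a representative for which $f(A)$ meets $B$ transversely, away from vertices, in at most $C|f|$ points.
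\item[(b)] For any fixed finite graph cutting a finite area hyperbolic surface into open disks, a loop that crosses the graph $N$ times has geodesic length at most $CN$.
\end{enumerate}

For (a), the curves $f(\alpha)$ and $f(\alpha')$ are in minimal position, so an ambient isotopy makes both of them geodesic \cite[Lemma 2.9]{FM}. Simple closed geodesics stay in a fixed compact set, where a geodesic segment of length one crosses $B$ a bounded number of times. A small perturbation gives general position. For (b), homotope the loop into the dual graph.

\begin{lem}\label{step}
Given $l<K$ and $C_0$, there is a constant $C_1$ with the following property. Let $e\geq0$, and let $W$ be an $(l+1)$-point representation with a Euclidean norm such that $\|W(f)\|\le(C_0|f|)^e$ for all $f\in\Gamma_{l+1}$. Then $\cH W$ has a Euclidean norm such that $\|\cH W(f)\|\le(C_1|f|)^{e+1}$ for all $f\in\Gamma_l$.
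\end{lem}

\begin{proof}
Constants in this proof may depend on $C_0$. Choose a midpoint $x_a$ in each edge $a$ of $A$, and a midpoint $x_b$ in each edge $b$ of $B$. Fix identifications of the surfaces $\Sigma_l\setminus x_a$ and $\Sigma_l\setminus x_b$ with $\Sigma_{l+1}$. These give norms on the fibers of the local system at the midpoints.

Represent $f\in\Gamma_l$ as in (a), with $N\le C|f|$ crossings. Let $p=f(p')$ be a crossing, where $p'\in a$ and $p\in b$. Define $f_p$ by first sliding $x_a$ along $a$ to $p'$, then applying $f$, and then sliding $p$ along $b$ to $x_b$. The two slides can be chosen to preserve $A$ and $B$ respectively. Then $f_p(A)$ still meets $B$ in $N$ points, one of which is $f_p(x_a)=x_b$. Our identifications make $f_p$ an element of $\Gamma_{l+1}$, and we claim that
\begin{equation}\label{lift}
|f_p|\le C|f|.
\end{equation}
Replace a short segment of $A$ through $x_a$ by a small circle around $x_a$. The resulting graph $A_a$ carries the fundamental group of $\Sigma_l\setminus x_a$, so the two filling curves of $\Sigma_{l+1}$ are homotopic to edge paths of bounded length in $A_a$. The circle can be chosen so that $f_p(A_a)$ meets $B$ in $N+1$ points. The images of the filling curves are therefore homotopic to loops crossing $B$ at most $C(N+1)$ times. Since $B$ cuts $\Sigma_l\setminus x_b$ into open disks, (b) gives \eqref{lift}.

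The group $H_0$ is a quotient of any fiber and $H_2$ is a subspace of any fiber. Give them the induced norms at a fixed midpoint. On both groups $f$ acts through any one $f_p$, and changing the midpoint alters the norm by a factor of at most $C^e$. So \eqref{lift} bounds the action of $f$ by $(C|f|)^e$.

The group $H_1$ is a quotient of the space of twisted cycles on $A$, which is a subspace of the orthogonal sum of the fibers at the points $x_a$. This defines a Euclidean norm $\|\cdot\|_A$ on $H_1$. The graph $B^*$ and the points $x_b$ define a norm $\|\cdot\|_B$ in the same way. Take a cycle on $A$ with coefficients $w_a$. Its image under $f$ is homologous to the cycle on $B^*$ whose coefficient on the edge dual to $b$ is
\[
\sum_{p\in f(A)\cap b}\pm\,W(f_p)\,w_{a(p)},
\]
where $a(p)$ is the edge containing $f^{-1}(p)$. By \eqref{lift},
\[
\|f_*v\|_B\le N(C|f|)^e\,\|v\|_A.
\]
Finally, a fixed homotopy of $B^*$ into $A$ acts on chains by a matrix whose entries are sums of boundedly many fixed elements of $\Gamma_{l+1}$, with signs. Hence $\|\cdot\|_A\le C^{e+1}\|\cdot\|_B$, and the lemma follows.
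\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
Fix a $G$-invariant Euclidean norm on the first homology of the cover of $\Sigma_k$. This homology is generated by finitely many cycles in the preimage of $A$. By (a), their images under any lift of $f\in\Gamma_k$ cross the preimage of $B$ at most $C|f|$ times. So every lift has norm at most $C|f|$, and $\|W_{k,j}(f)\|\le(C|f|)^j$. Applying Lemma~\ref{step} $k$ times gives $\|V_{k,j}(\varphi)\|\le(C|\varphi|)^{j+k}$. Enlarge $C$ so that $C|\varphi|\ge1$ always, and take the orthogonal sum.

For the last assertion, apply this bound to $\varphi^N$. The exponential growth rate of the length of any curve under iteration of $\varphi$ is at most $h(\varphi)$ \cite{Thurston}. Now take $N$th roots and let $N\to\infty$.
\end{proof}

\section{Traces}\label{TRACES}

We come to the main result.

\begin{thm}\label{main}
For every $\varphi\in\Mod(\Sigma)$ there is a constant $c_\varphi$ such that, for all $m\ge2$,
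\[
m\,h(\varphi)-c_\varphi\log m\ \le\ \log r(\rho_m(\varphi))\ \le\ (m+K)\,h(\varphi).
\]
In particular $\frac1m\log r(\rho_m(\varphi))\to h(\varphi)$.
\end{thm}

Only the lower bound remains. An invertible integer matrix has spectral radius at least one, so we may assume that $h(\varphi)>0$. We are also free to replace $\varphi$ by a power. So let $\varphi$ be a product of Dehn twists and of pseudo-Anosov maps on subsurfaces $Y_1,\dots,Y_t$, all with disjoint supports. Let $\lambda_i$ be the stretch factor on $Y_i$, and let $\lambda=\max\lambda_i=e^{h(\varphi)}$.

Form a closed surface from $Y_i$ by filling its punctures and collapsing its boundary circles to points, and call these points {\em marked}. Let $f_i$ be the pseudo-Anosov homeomorphism of this closed surface. We may assume that $f_i$ fixes every marked point, every singular point, and every prong at these points. An {\em odd point} of $f_i$ is an unmarked singular point with an odd number of prongs. By the Euler--Poincar\'e formula, $f_i$ has at most $2|\chi(Y_i)|\le K$ odd points.

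It is convenient to represent $\varphi$ by a homeomorphism whose fixed points have room around them. Blow up each of the finitely many fixed points of $f_i$ to its circle of directions. On such a circle, the induced map has a lift $u\colon\mathbf R\to\mathbf R$ with $|u(\theta)-\theta|<2\pi$ for all $\theta$. Attach a collar $[0,1]\times S^1$ along $\{1\}\times S^1$, and extend the map by
\[
(s,\theta)\mapsto\bigl(s,\ \theta+s(u(\theta)-\theta)\bigr).
\]
We obtain a homeomorphism of a compact surface $R_i$. Its fixed set consists of $\partial R_i$ and finitely many radial segments attached to $\partial R_i$.

Embed $R_i$ in the interior of $Y_i$. Its complement there consists of a collar of each boundary circle, a punctured disk at each puncture, and a disk $E_x$ for each unmarked fixed point $x$ of $f_i$. Then $\varphi$ has a representative $F$ with the following description.
\begin{itemize}
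\item On each $R_i$ it is the map just constructed.
\item On each of finitely many further disjoint annuli it is a Dehn twist with no interior fixed points.
\item On the closure $I$ of the rest of $\Sigma$ it is the identity.
\end{itemize}
Each component of the fixed set of $F$ is a component of $I$ with some segments attached. If $x$ is an unmarked singular point with $p$ prongs, then the component containing $E_x$ has the same fixed point index as $x$, which is $1-p$.

\begin{lem}\label{lefschetz}
Let $k\le K$, and let $L_j$ be the alternating sum of the traces of $\varphi$ on the graded pieces of $V_{k,j}$. For each sequence of $k$ components of $I$, repetitions allowed, choose one $k$-tuple $z$ in the interiors of those components. There are integers $\iota(z)$ such that
\begin{equation}\label{series}
\sum_{j\ge0}L_jT^j=\frac1{|G|}\sum_z\sum_{\widehat F}\frac{\iota(z)}{\det\bigl(1-T\widehat F_*\bigr)}.
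\end{equation}
Here $\widehat F$ runs over the lifts of $F$ to $\widehat\Sigma_z$, acting on $H_1(\widehat\Sigma_z;\Q)$. If the points of $z$ lie in the disks of distinct unmarked singular points, with $p_1,\dots,p_k$ prongs, then $\iota(z)=\prod(1-p_i)$.
\end{lem}

\begin{proof}
We use the Lefschetz formula with local coefficients; see \cite{Jiang}. Suppose a self-map of a compact surface is covered by an endomorphism of a local system, and that its fixed set has finitely many components $Q$, each path connected. Then the alternating sum of its traces on twisted homology is $\sum_Q\ind(Q)\,\tr_Q$. Here $\ind(Q)$ is the fixed point index, and $\tr_Q$ is the trace on the fiber at any point of $Q$.

Let $z'$ be an $l$-tuple in the interior of $I$. Remove small open neighborhoods of $z'$ and of the punctures, all lying in $I$. This leaves a compact $F$-invariant deformation retract of $\Sigma_{z'}$, and the components of its fixed set still correspond to the components of $I$. So for any graded $(l+1)$-point representation $W$, the alternating trace of $F$ on $(\cH W)(z')$ is an integer combination of its alternating traces on the spaces $W(z',y)$, with one point $y$ in each component of $I$. The coefficients do not depend on $W$. If $y\in E_x$ for an unmarked $p$-pronged singular point $x$, and $E_x$ contains no point of $z'$, then the coefficient is $1-p$.

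Applying this $k$ times gives $L_j=\sum_z\iota(z)\,\tr(F\mid W_{k,j}(z))$. The trace on the $G$-invariants is the average of the traces of all the lifts. Finally, $\sum_j\tr(\Sym^jM)\,T^j=\det(1-TM)^{-1}$ for any matrix $M$.
\end{proof}

The next lemma locates the poles in \eqref{series} that are nearest to zero. It rests on a classical fact, for which see \cite{BandBoyland,McMullen}. Let $f$ be a pseudo-Anosov homeomorphism of a closed surface with stretch factor $\mu$, where one-pronged singularities are allowed. Then $f$ has spectral radius at most $\mu$ on first homology. Equality holds if and only if the invariant foliations are orientable, and in that case $\mu$ or $-\mu$ is an eigenvalue.

\begin{lem}\label{eigenvalues}
Let $z$ be a tuple of at most $K$ points in the interior of $I$, and let $\widehat F$ be a lift of $F$ to $\widehat\Sigma_z$.
\begin{enumerate}
\item We have $r(\widehat F_*)\le\lambda$.
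\item If $r(\widehat F_*)=\lambda$, then there is an $i$ with $\lambda_i=\lambda$ such that $z$ meets $E_x$ for every odd point $x$ of $f_i$.
\item If $\lambda_i=\lambda$ and $z$ consists of one point in $E_x$ for each odd point $x$ of $f_i$, then $\lambda^N$ is an eigenvalue of $\widehat F_*^N$ for some $N\ge1$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $N$ so that $\widehat F^N$ is the identity over $I\setminus z$ and preserves each component over each $R_i$ and each twisting annulus. Outside the preimage of the $R_i$, the map $\widehat F^N$ is a product of Dehn twists, so it acts unipotently on homology there. By the Mayer--Vietoris sequence, its eigenvalues other than $1$ on $H_1(\widehat\Sigma_z)$ are those it has on the components $\widehat R$ of the preimages of the $R_i$.

Collapsing the collars of $\widehat R$ to points does not change these eigenvalues. It produces a closed surface on which $\widehat F^N$ acts as a lift of $f_i^N$, hence as a pseudo-Anosov map with stretch factor $\lambda_i^N$. This proves (1). It also shows that $r(\widehat F_*)=\lambda$ if and only if the foliations are orientable on some $\widehat R$ lying over an $R_i$ with $\lambda_i=\lambda$.

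Suppose they are, and let $x$ be an odd point of $f_i$. If $E_x$ contained no point of $z$, the cover would be trivial over $E_x$. The lifted foliations would then have a singular point with an odd number of prongs, which is impossible. This proves (2).

In (3), the obstruction to orienting the foliations of $f_i$ is a homomorphism $\pi_1(Y_i\setminus z)\to\Zed/2$, since it extends over the singular points with an even number of prongs. By Lemma~\ref{cover} it vanishes in the cover. So $\pm\lambda^N$ is an eigenvalue of $\widehat F_*^N$, and doubling $N$ removes the sign.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Among the $f_i$ with $\lambda_i=\lambda$, choose one with the fewest odd points, and let $k$ be their number. Let $z^0$ consist of one point in the disk of each of them.

Marking these $k$ odd points lifts $\varphi$ to a mapping class of $(\Sigma,z^0)$, and this lifting commutes with taking powers. The lifted class is represented by $F$, because twists about once-marked disks are trivial. So by Lemma~\ref{eigenvalues}(3), after replacing $\varphi$ by a further power and rebuilding $F$, we may assume that $\lambda$ itself is an eigenvalue of some lift of $F$ to $\widehat\Sigma_{z^0}$. We take $z^0$ to be one of the tuples in \eqref{series}.

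Consider \eqref{series} for this value of $k$ and for real $T$ with $0<T<1/\lambda$. By Lemma~\ref{eigenvalues}(1) none of the determinants vanishes on this interval, so all of them are positive. As $T$ increases to $1/\lambda$, a term stays bounded unless $\lambda$ is an eigenvalue of $\widehat F_*$.

Suppose it is. By Lemma~\ref{eigenvalues}(2), the tuple $z$ meets the disks of all the odd points of some $f_i$ with $\lambda_i=\lambda$. There are at least $k$ such disks and $z$ has only $k$ points, so it has exactly one point in each. Hence $\iota(z)=\prod(1-p_i)$, which is nonzero and has sign $(-1)^k$.

Thus all the unbounded terms have the same sign, and $z^0$ provides at least one of them. It follows that the rational function $\sum L_jT^j$ has a pole at $1/\lambda$. Multiply it by a polynomial $\sum_{i=0}^dq_iT^i$ chosen to leave a simple pole at $1/\lambda$ and no other finite pole. Comparing coefficients gives a number $c\neq0$ such that
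\[
\sum_{i=0}^dq_iL_{m-i}=c\lambda^m
\]
for all large $m$. Therefore $\max_{j\le m}|L_j|\ge c'\lambda^m$ for all large $m$, where $c'>0$ depends only on $\varphi$. For $j\le m$ the representation $V_{k,j}$ is a summand of $\rho_m$, so
\[
|L_j|\le r(\rho_m(\varphi))\dim\rho_m.
\]
Since $\dim\rho_m=O(m^b)$, the lower bound holds for all large $m$. Enlarging $c_\varphi$ takes care of the remaining values.
\end{proof}

\section{Teichm\"uller space}\label{TEICH}

Let $\cT$ be the Teichm\"uller space of $\Sigma$. Let $d$ be the Teichm\"uller metric, that is, half the logarithm of the least dilatation. The two preceding sections combine to give the following.

\begin{thm}\label{teich}
There are a constant $\kappa$ and Euclidean norms $\|\cdot\|_X$ on the space of each $\rho_m$, indexed by $X\in\cT$, such that $\|\rho_m(\varphi)v\|_{\varphi X}=\|v\|_X$ and the function
\[
d_m(X,Y)=\log\max_{v\ne0}\frac{\|v\|_X}{\|v\|_Y}
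\]
has the following properties.
\begin{enumerate}
\item We have $|d_m(X,Y)|\le(m+\kappa)\,d(X,Y)$ for all $X,Y$ and $m$.
\item The functions $\frac1md_m$ converge to $d$, uniformly on compact subsets of $\cT\times\cT$.
\end{enumerate}
In particular, $\frac1m\log\|\rho_m(\varphi)\|_X\to d(X,\varphi X)$ for all $\varphi$ and $X$.
\end{thm}

\begin{proof}
Let $o\in\cT$ be the hyperbolic structure fixed in Section~\ref{NORMS}. The square of the hyperbolic length of a curve is at most the area times its extremal length. Extremal lengths change by a factor of at most $e^{2d}$ over distance $d$. Hence $|\varphi|\le Ce^{d(o,\varphi o)}$, and Theorem~\ref{upper} gives
\begin{equation}\label{lipschitz}
\|\rho_m(\varphi)\|\le C^{m+K}e^{(m+K)\,d(o,\varphi o)}.
\end{equation}
A mapping class is determined up to bounded ambiguity by the images of $\alpha$ and $\alpha'$, and the number of simple closed geodesics grows polynomially with the length. So there is a number $\delta>0$ such that at most $Ce^{\delta R}$ classes satisfy $d(o,\varphi o)\le R$. Put $\kappa=K+\delta$ and
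\[
\|v\|_X^2=\sum_{\varphi\in\Mod(\Sigma)}e^{-2(m+\kappa)\,d(X,\varphi o)}\,\bigl\|\rho_m(\varphi)^{-1}v\bigr\|^2.
\]
The series converges by \eqref{lipschitz}. It defines an equivariant family of Euclidean norms, and (1) follows from the triangle inequality for $d$.

The function $d_m$ also satisfies the triangle inequality, and by equivariance the operator norm of $\rho_m(\varphi)$ with respect to $\|\cdot\|_X$ is $\exp d_m(X,\varphi X)$. Suppose that $X$ and $Y$ lie on the axis of a pseudo-Anosov class $\varphi$. After replacing $\varphi$ by a positive or negative power, we may assume that $Y$ lies between $X$ and $\varphi X$. Since $d(X,\varphi X)=h(\varphi)$, part (1) gives
\[
\log r(\rho_m(\varphi))\le d_m(X,\varphi X)\le d_m(X,Y)+(m+\kappa)\bigl(h(\varphi)-d(X,Y)\bigr).
\]
Divide by $m$ and apply Theorem~\ref{main}. We obtain $\liminf\frac1md_m(X,Y)\ge d(X,Y)$. Together with (1), this proves convergence at $(X,Y)$.

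Such pairs $(X,Y)$ are dense in $\cT\times\cT$. Indeed, the pairs of invariant foliations of pseudo-Anosov classes are dense among all pairs of projective measured foliations \cite{MP}. Taking vertical and horizontal foliations identifies the space of nonzero quadratic differentials homeomorphically with the open set of jointly filling pairs of measured foliations \cite{GM}. So the differentials tangent to pseudo-Anosov axes are dense, and every Teichm\"uller segment is a limit of segments of axes.

By (1) and the triangle inequality, the functions $\frac1md_m$ with $m\geq1$ are uniformly Lipschitz. Convergence on a dense set therefore implies (2).
\end{proof}

\section{Remarks}\label{REMARKS}

The Euclidean norms on an $N$-dimensional real vector space form the symmetric space $\mathrm{GL}(N,\mathbf R)/\mathrm O(N)$, and $\max\{d_m(X,Y),d_m(Y,X)\}$ is the distance between two of them in an invariant Finsler metric. So Theorem~\ref{teich} gives equivariant maps from $\cT$ to symmetric spaces which, after rescaling, are as close to isometric as we please on any given compact set. They are not claimed to be holomorphic. For closed surfaces of genus at least two, Markovic \cite{Markovic} showed that holomorphic maps to the disk do not recover the Teichm\"uller metric.

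The cover of Lemma~\ref{cover} is needed only for reducible classes. If $\varphi$ is pseudo-Anosov on all of $\Sigma$, the orientation character is defined on the whole of $\pi_1\Sigma_z$, and one can take $D=2$. The proof of Theorem~\ref{main} also gives an exact statement. For a suitable power of any $\varphi$ of positive entropy, and a suitable $k$, the character series \eqref{series} is a rational function whose least positive pole is the reciprocal of the largest stretch factor of that power.

We have not shown that any single $\rho_m$ is faithful. Theorem~\ref{main} implies that each pseudo-Anosov class has $r(\rho_m(\varphi))>1$ for large $m$, but the bound on $m$ depends on $\varphi$, through the number and size of the competing terms in \eqref{series}. If one value of $m$ worked for every pseudo-Anosov class, the kernel of $\rho_m$ would be a normal subgroup containing no such class, and would therefore be finite \cite{Ivanov}. As $\Mod(\Sigma)$ is residually finite \cite{FM}, it would then be linear over $\Zed$. We do not know whether such an $m$ exists.

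\end{document}
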